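\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\id{\mathrm{id}}
\newcommand\Ha{\mathcal H}
\DeclareMathOperator*{\essinf}{ess\,inf}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Porous sets and quasiconformal Jacobians]{Porous sets, Muckenhoupt distance functions and the quasiconformal Jacobian problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E\subset\R^n$, $n\ge2$, be porous and let $\alpha>0$. We prove that the distance weight $d_E^{\,-\alpha}$ is comparable to the Jacobian of a quasiconformal self-map of $\R^n$ if and only if it is a Muckenhoupt $A_1$ weight, that is, if and only if $\alpha<n-\dim_A E$. As a consequence, for $0<\theta<1$, the $\theta$-snowflake of an arbitrary set $E\subset\R^n$ embeds bi-Lipschitzly into the same space $\R^n$ if and only if $\dim_A E<\theta n$. This gives the optimal target dimension in Assouad's embedding theorem for all snowflakes of $\R^k$, and for all sufficiently small snowflake exponents in any doubling space of positive dimension. We also show that porosity cannot be replaced by weak porosity, and we determine the porous sets for which a positive power of $d_E$ is comparable to a quasiconformal Jacobian.
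\end{abstract}

\maketitle

\section{Introduction}
\label{sec_intro}

A large supply of Muckenhoupt weights comes from geometry. If $d_E$ denotes the distance to a nonempty set $E\subset\R^n$, the functions $d_E^{\,-\alpha}$ are called \emph{distance weights}. They appear in Hardy--Sobolev inequalities and in degenerate elliptic equations, and their properties reflect the distribution of the holes of $E$. The set $E$ is \emph{porous} if there is $c>0$ such that every ball $B(x,r)$, $0<r<\infty$, contains a ball of radius $cr$ disjoint from $E$. Equivalently, the Assouad dimension $\dim_A E$ is less than $n$ \cite[Theorem 5.2]{Lu}. Dyda, Ihnatsyeva, Lehrb\"ack, Tuominen and V\"ah\"akangas \cite[Theorem 1.1]{DILTV} proved the following.

\begin{theorem}
\label{thm_DILTV}
Let $\emptyset\ne E\subset\R^n$ be porous and let $\alpha>0$. Then the following are equivalent:
\begin{enumerate}[label=\upshape(\alph*)]
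\item $d_E^{\,-\alpha}\in A_1$.
\item $d_E^{\,-\alpha}\in A_\infty$.
\item $\alpha<n-\dim_A E$.
\end{enumerate}
\end{theorem}

For general $E$, some negative power of $d_E$ lies in $A_1$ exactly when $E$ is \emph{weakly porous} \cite{ALMV}, and some negative power lies in $A_\infty$ exactly when $E$ is \emph{median porous} \cite{PU}. Goksan and Uriarte-Tuero \cite{GU} recently completed the corresponding one-sided theory on the line. In all of these cases the range of exponents is known, so membership of distance weights in the Muckenhoupt classes is now well understood.

On the line, such membership has a geometric meaning: an $A_\infty$ weight is the derivative of a quasisymmetric homeomorphism, so it can be removed by a controlled change of variables. Whether this can be done in higher dimensions is a much harder question.

\begin{definition}
A weight $w$ on $\R^n$, $n\ge2$, is a \emph{Jacobian weight} if there are a quasiconformal map $f:\R^n\to\R^n$ and $C\ge1$ such that $C^{-1}w\le J_f\le Cw$ a.e.
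\end{definition}

Jacobian weights belong to $A_\infty$ by a theorem of Gehring \cite{Ge}. The \emph{quasiconformal Jacobian problem} of David and Semmes \cite{DS} asks for a description of them; see \cite{HS,BHS1}. David and Semmes found a necessary condition, called strong $A_\infty$, which every $A_1$ weight satisfies. Semmes \cite{Se} showed that it is not sufficient in $\R^3$, using a large positive power of the distance to a wild Cantor set, and Laakso \cite{La} gave a planar counterexample. The question for $A_1$ weights was answered by Bishop \cite{Bi}.

\begin{theorem}
\label{thm_Bishop}
There is an $A_1$ weight on $\R^2$ which is not a Jacobian weight.
\end{theorem}

Bishop's weight blows up on a non-porous carpet of area zero. In the positive direction, there are constructions of Jacobian weights from logarithmic potentials of small measures \cite{BHS2} and from Riesz potentials of doubling measures \cite{KMW}. There are also quasiconformal Jacobians that blow up on a given set of Hausdorff dimension less than one \cite{KM}. The closest precedents for the present paper concern flat sets: the snowballs of David and Toro \cite{DT}, which correspond to a hyperplane and small $\alpha$, and the work on Grushin spaces of Wu \cite{Wu} and of Romney and Vellis \cite{RV}.

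Our main result solves the Jacobian problem for the negative powers of the distance to an arbitrary porous set, in every dimension. For these weights, the Muckenhoupt condition is the only obstruction.

\begin{theorem}
\label{thm_main}
Let $n\ge2$, let $\emptyset\ne E\subset\R^n$ be porous, and let $\alpha>0$. Then the following are equivalent:
\begin{enumerate}[label=\upshape(\alph*)]
\item $d_E^{\,-\alpha}$ is a Jacobian weight.
\item $d_E^{\,-\alpha}\in A_1$.
\item $d_E^{\,-\alpha}\in A_\infty$.
\item $\alpha<n-\dim_A E$.
\end{enumerate}
\end{theorem}

The map in (a) distorts distances on $E$ by an exact power. For a metric space $X$ and $0<\theta<1$, let $X^\theta$ be the \emph{snowflake} obtained by raising the metric to the power $\theta$. Assouad \cite{As} proved that, if $X$ is doubling, then $X^\theta$ embeds bi-Lipschitzly into some Euclidean space. Naor and Neiman \cite{NN} showed that the target dimension can be kept bounded as $\theta\to1$. For subsets of $\R^n$ we obtain a statement with no loss of dimension.

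\begin{theorem}
\label{thm_snow}
Let $n\ge2$, $\emptyset\ne E\subset\R^n$ and $0<\theta<1$. Then the following are equivalent:
\begin{enumerate}[label=\upshape(\alph*)]
\item $E^\theta$ embeds bi-Lipschitzly into $\R^n$.
\item There is a quasiconformal map $f:\R^n\to\R^n$ such that $|f(x)-f(y)|\approx|x-y|^\theta$ for all $x,y\in E$.
\item $\dim_A E<\theta n$.
\end{enumerate}
\end{theorem}

In particular, $(\R^k)^\theta$ embeds bi-Lipschitzly into $\R^n$ if and only if $k<\theta n$. The case of an interval goes back to Assouad \cite{As}, and the case $n=k+1$ with $\theta$ close to $1$ is due to David and Toro \cite{DT}. We do not know of an earlier proof of the general case. Corollary \ref{cor_Assouad} gives a version for abstract doubling spaces.

Here is an outline of the proof of Theorem \ref{thm_main}. We build the map one scale at a time, in the spirit of Nash's corrugations \cite{Na}. At each scale the Jacobian must be multiplied by a large factor near $E$, and the difficulty is to stop the distortion from accumulating. There is no extra dimension in which to corrugate. Nor can the corrections be similarities near $E$, since $E$ may be connected.

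We therefore allow the distortion to be large, and we stretch only in the direction in which the current derivative is \emph{smallest}. Such a stretch may have a huge gradient, but it hardly changes the norm of the derivative when the distortion is already large. Since it increases the determinant, it reduces the distortion. Stretching along lines on a small set is familiar from the work of Alberti, Cs\"ornyei and Preiss \cite{ACP}. It requires every line in the chosen direction to meet the set in small length, which fails if $E$ contains segments. We remove this obstruction by a random perturbation whose bi-Lipschitz constant depends only on $n$ (Lemma \ref{lem_general}). The perturbation is found with the Lov\'asz local lemma, a tool also used in \cite{NN}.

This proves the theorem for small $\alpha$. The threshold depends only on $n$ and $\dim_A E$, and not on the porosity constant. We can therefore apply the result again to the image of $E$, and finitely many compositions give the whole range.

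Our last two results concern the limits of Theorem \ref{thm_main}. The first shows that it does not extend to weakly porous sets, and hence not to median porous sets.

\begin{theorem}
\label{thm_weak}
There is a weakly porous set $E\subset\R^2$ such that $d_E^{\,-1}$ belongs to $A_1$ but is not a Jacobian weight.
\end{theorem}

The second shows that the sign of the exponent matters. We say that $E$ is \emph{porous on lines} if there is $c>0$ such that every segment $I$ contains a point $x$ with $d_E(x)\ge c|I|$. Such sets appear in \cite{KMW}, where they are called uniformly linearly non-convex.

\begin{theorem}
\label{thm_pos}
Let $n\ge2$ and let $\emptyset\ne E\subset\R^n$ be porous. Then the following are equivalent:
\begin{enumerate}[label=\upshape(\alph*)]
\item $d_E^{\,\alpha}$ is a Jacobian weight for some $\alpha>0$.
\item $d_E^{\,\alpha}$ is a Jacobian weight for all sufficiently small $\alpha>0$.
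\item $E$ is porous on lines.
\end{enumerate}
\end{theorem}

We do not determine the exact range of positive exponents. The example in \cite{Se} shows that it depends on how $E$ sits topologically in $\R^n$.

Section \ref{sec_prelim} collects notation and standard facts. Section \ref{sec_step} contains the construction at a single scale. We iterate it in Section \ref{sec_small} and prove Theorem \ref{thm_main} in Section \ref{sec_range}. Theorems \ref{thm_snow} and \ref{thm_weak} are proved in Section \ref{sec_conseq}, and Theorem \ref{thm_pos} in Section \ref{sec_extra}.

\section{Preliminaries}
\label{sec_prelim}

\subsection{Notation}

Throughout, $n\ge2$. We write $F_r=\{x:d_F(x)<r\}$. The symbol $|\cdot|$ denotes the Lebesgue measure of a set, the length of a segment, or the operator norm of a linear or bilinear map. The Jacobian of $f$ is $J_f=\det Df$. A \emph{diffeomorphism} is a smooth orientation-preserving diffeomorphism of $\R^n$ onto itself. The letter $C$ denotes constants depending only on $n$. The constants implied by $\lesssim$ and $\approx$ may also depend on the set, the exponents and the quasiconformal map under discussion.

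Fix a smooth function $\psi\ge0$, supported in $(-1,1)^n$, whose translates $\psi_z=\psi(\cdot-z)$, $z\in\Z^n$, sum to $1$. By mollification, for each set $F$ and $r>0$ there is a smooth cutoff $\chi$ with
\begin{equation}
\label{eq_cutoff}
0\le\chi\le1,\quad \chi=1\text{ on }F_{r/2},\quad \chi=0\text{ off }F_r,\quad |D^j\chi|\le Cr^{-j}\quad(j=1,2).
\end{equation}

\subsection{Thin sets}

The \emph{Assouad dimension} $\dim_A X$ of a metric space is the infimum of the $s\ge0$ such that, for all $0<r<R$, every ball of radius $R$ can be covered by at most a constant times $(R/r)^s$ balls of radius $r$. It is a bi-Lipschitz invariant, and $\dim_A X^\theta=\theta^{-1}\dim_A X$.

\begin{definition}
Let $\sigma>0$ and $M\ge1$. A nonempty set $F\subset\R^n$ is \emph{$(\sigma,M)$-thin} if
\[
|F_r\cap B(x,R)|\le M(r/R)^\sigma R^n\qquad\text{for all }x\in\R^n\text{ and }0<r\le R.
\]
\end{definition}

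Dilations preserve this property, and the image of a $(\sigma,M)$-thin set under an $L$-bi-Lipschitz self-map of $\R^n$ is $(\sigma,L^{2n}M)$-thin. If $\dim_A E<n-\sigma$, then $E$ is $(\sigma,M)$-thin for some $M$. Summing over the sets $E_{2^{-j}R}$, we find that, for $0<\alpha<n-\dim_A E$,
\begin{equation}
\label{eq_Aikawa}
\int_{B(x,R)}d_E^{\,-\alpha}\approx R^{n-\alpha}\qquad(x\in E,\ R>0).
\end{equation}
The lower bound holds because $d_E\le R$ on the ball.

\subsection{Quasiconformal maps}

An orientation-preserving homeomorphism $f\in W^{1,n}_{\rm loc}(\R^n,\R^n)$ is \emph{$K$-quasiconformal} if $|Df|^n\le KJ_f$ a.e. Such maps and their inverses preserve null sets. Compositions are quasiconformal, and the chain rule and the change of variables formula hold. We also use the following standard facts; see \cite{Ge,IM,Va}.

\begin{proposition}
\label{prop_qc}
Let $f$ and $f_1,f_2,\dots$ be $K$-quasiconformal self-maps of $\R^n$.
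\begin{enumerate}[label=\upshape(\alph*)]
\item $J_f\in A_\infty$.
\item $|f(x)-f(y)|^n\approx\int_{B(x,|x-y|)}J_f$, with constants depending only on $n$ and $K$.
\item If $f_j(0)=0$ and $\int_{B(0,1)}J_{f_j}\approx1$, then a subsequence converges locally uniformly to a $K$-quasiconformal map, and its Jacobians converge weakly, as measures, to the Jacobian of the limit.
\end{enumerate}
\end{proposition}

\begin{lemma}
\label{lem_limit}
Let $w$ be a weight, let $f_j$ be $K$-quasiconformal, and let $L\ge1$. Suppose that, for each ball $B$, we have $L^{-1}\int_Bw\le\int_BJ_{f_j}\le L\int_Bw$ for all large $j$. Then $w$ is a Jacobian weight.
\end{lemma}

\begin{proof}
Let $f$ be a limit of a subsequence of $f_j-f_j(0)$, as in Proposition \ref{prop_qc}(c). The measure $J_f\,dx$ does not charge spheres, so $\int_BJ_{f_j}\to\int_BJ_f$ along the subsequence, for every ball $B$. Now apply the Lebesgue differentiation theorem.
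\end{proof}

\section{Expanding a neighbourhood of a thin set}
\label{sec_step}

We first move a thin set so that, in a given range of scales, no line spends much time near it. We use the local lemma in the following form \cite[Corollary 5.1.2]{AS}. Suppose that each of finitely many events has probability at most $p$ and is mutually independent of all but at most $D$ of the others. If $ep(D+1)\le1$, then with positive probability none of them occurs.

\begin{lemma}
\label{lem_general}
Let $0<\sigma\le1$, and let $F$ be $(\sigma,M)$-thin. For every integer $\lambda\ge\lambda_0(n,\sigma,M)$, there is a diffeomorphism $S$ such that:
\begin{enumerate}[label=\upshape(\alph*)]
\item $|S-\id|\le1$, $|DS-I|\le\frac12$, $|D^2S|\le C$, and $S=\id$ off $F_{4n}$.
\item Every segment of length $\lambda$ meets $S(F)_{1/\lambda}$ in a set of length at most $\lambda^{1-\sigma/2}$.
\end{enumerate}
\end{lemma}

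\begin{proof}
We construct the inverse of $S$. For vectors $\xi_z\in\overline{B(0,c)}$, $z\in\Z^n$, put
\[
\Phi(y)=y+\sum_z\psi_z(y)\xi_z .
\]
Fix $c=c(n)\in(0,1)$ so small that $|D\Phi-I|\le\frac14$ for every choice of the $\xi_z$. Then $\Phi$ is a diffeomorphism with $|\Phi-\id|\le c$ and $|D^2\Phi|\le C$.

Choose the $\xi_z$ independently and uniformly at random, and let $U=F_{6/\lambda}$. For each $y$, there is $z$ with $\psi_z(y)\ge2^{-n}$. Conditioning on the other variables, we see that $\Phi(y)$ has a density bounded by $C$ and supported in $B(y,1)$. Hence
\begin{equation}
\label{eq_prob}
\mathbb P(\Phi(y)\in U)\le C|U\cap B(y,1)|\le CM\lambda^{-\sigma}.
\end{equation}

Let $I$ be a segment of length $\lambda$, and let $X_I=\Ha^1(I\cap\Phi^{-1}(U))$. Divide $I$ into consecutive unit segments $I_1,\dots,I_\lambda$, and write $X_I=\sum_jX_j$ accordingly. Then $0\le X_j\le1$, and \eqref{eq_prob} gives
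\[
\mathbb E\,e^{X_j}\le1+2\,\mathbb EX_j\le\exp(CM\lambda^{-\sigma}).
\]
The variable $X_j$ depends only on those $\xi_z$ for which $z$ is within $\sqrt n$ of $I_j$. Thus the $X_j$ with $j$ in a fixed residue class modulo $3n$ are independent. Applying Markov's inequality to the exponential of the sum over each class, we get
\begin{equation}
\label{eq_tail}
\mathbb P\bigl(X_I>\lambda^{1-\sigma/2}\bigr)
\le3n\exp\Bigl(CM\lambda^{1-\sigma}-\frac{\lambda^{1-\sigma/2}}{3n}\Bigr)
\le\exp(-\lambda^{1/3})
\end{equation}
for large $\lambda$.

Let $\mathcal I$ be the countable family of segments $\{a+\tau e:0\le\tau\le\lambda\}$, where $a\in(n\lambda)^{-1}\Z^n$ and $e$ lies in a fixed maximal $\lambda^{-2}$-separated subset of the unit sphere. Each $I\in\mathcal I$ comes within $2\sqrt n$ of at most $C\lambda^{4n}$ others, and $X_I$ is independent of the variables attached to all the remaining segments. By \eqref{eq_tail} and the local lemma, if $\lambda$ is large, any finitely many of the conditions
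\begin{equation}
\label{eq_good}
X_I\le\lambda^{1-\sigma/2},\qquad I\in\mathcal I,
\end{equation}
can be satisfied simultaneously. Since $U$ is open, Fatou's lemma shows that $X_I$ is a lower semicontinuous function of $(\xi_z)$. Each condition therefore defines a closed subset of the compact space $\overline{B(0,c)}{}^{\,\Z^n}$, and some choice of $(\xi_z)$ satisfies all of them.

Now replace $\xi_z$ by $0$ whenever $d_F(z)>\sqrt n+2$. This does not change $\Phi$ on $F_2$, and $\Phi^{-1}(U)\subset F_2$ both before and after the replacement. So \eqref{eq_good} still holds, and now $\Phi=\id$ off $F_{4n}$. The map $S=\Phi^{-1}$ satisfies (a).

Finally, any segment of length $\lambda$ stays within $2/\lambda$ of a member of $\mathcal I$, when both are parametrized by arc length. If a point of the former lies in $S(F)_{1/\lambda}$, then the corresponding point $y$ of the latter lies in $S(F)_{3/\lambda}$. Since $\Phi$ is $2$-Lipschitz, $\Phi(y)\in U$. Thus (b) follows from \eqref{eq_good}.
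\end{proof}

The next proposition is the step that will be iterated. In part (d), it is essential that the coefficient of $|A|$ does not depend on $\lambda$. For $x\in\R^n$, write
\[
Z(x)=\{z\in\Z^n:|z-x|\le2\sqrt n\}.
\]

\begin{proposition}
\label{prop_step}
There are constants $C_1,m\ge1$, depending only on $n$, with the following property. Let $0<\sigma\le1$, let $E$ be $(\sigma,M)$-thin, and let $\lambda\ge\lambda_1(n,\sigma,M)$ be an integer. For each $z\in\Z^n$, let $e_z$ be a unit vector and let $1\le\Gamma_z\le\frac12\lambda^{\sigma/2}$. Then there is a diffeomorphism $g$ such that:
\begin{enumerate}[label=\upshape(\alph*)]
\item $|g-\id|\le1$, and $g=\id$ off $E_1$.
\item $|Dg|\le\lambda^m$, $|D^2g|\le\lambda^m$ and $J_g\ge C_1^{-1}$ on $\R^n$.
\item If $d_E(x)<\lambda^{-m}$, then
\[
C_1^{-1}\min_{z\in Z(x)}\Gamma_z\le J_g(x)\le C_1\max_{z\in Z(x)}\Gamma_z .
\]
\item For every $x\in\R^n$ and every $n\times n$ matrix $A$,
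\[
|A\,Dg(x)|\le C_1|A|+\lambda^m\max_{z\in Z(x)}|Ae_z|.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $N=3^n$, and let $Z_1,\dots,Z_N$ be the residue classes of $\Z^n$ modulo $3$. The cubes $Q_z=z+(-\frac32,\frac32)^n$, $z\in Z_i$, are pairwise disjoint. We treat the class $Z_i$ at the scale $\rho_i=\lambda^{-3i}$.

\underline{Step 1}: \emph{General position.} Let $F^0=E$. Given $F^{i-1}$, apply Lemma \ref{lem_general} to $\rho_i^{-1}F^{i-1}$ and scale back, to obtain a diffeomorphism $S_i$. Put $F^i=S_i(F^{i-1})$. Each $S_i$ is $2$-bi-Lipschitz, so all the $F^i$ are $(\sigma,CM)$-thin, and one threshold for $\lambda$ serves for all $i$. We have
\[
|S_i-\id|\le\rho_i,\qquad |DS_i-I|\le\tfrac12,\qquad |D^2S_i|\le C/\rho_i,
\]
and $S_i=\id$ off $(F^{i-1})_{4n\rho_i}$. Moreover, with $\ell_i=\lambda\rho_i$,
\begin{equation}
\label{eq_lines}
\Ha^1\bigl(I\cap(F^i)_{\rho_i/\lambda}\bigr)\le\lambda^{-\sigma/2}\ell_i
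\quad\text{for every segment $I$ of length $\ell_i$.}
\end{equation}
Let $S=S_N\circ\dots\circ S_1$.

\underline{Step 2}: \emph{Stretching.} Let $\chi_i$ be the cutoff \eqref{eq_cutoff} for the set $F^i$ and $r=\rho_i/\lambda$. For $z\in Z_i$, define
\[
u_z=\bigl(\Gamma_z^{\psi_z}-1\bigr)\chi_i,
\qquad
b_z(x)=\int_0^{\ell_i}\Bigl(1-\frac{\tau}{\ell_i}\Bigr)u_z(x-\tau e_z)\,d\tau .
\]
Since $0\le u_z\le\frac12\lambda^{\sigma/2}$, \eqref{eq_lines} shows that the average of $u_z$ over any segment of length $\ell_i$ is at most $\frac12$. Hence $0\le b_z\le\ell_i$. Integration by parts gives
\[
\partial_{e_z}b_z(x)=u_z(x)-\frac1{\ell_i}\int_0^{\ell_i}u_z(x-\tau e_z)\,d\tau,
\]
and therefore
\begin{equation}
\label{eq_detT}
\tfrac12(1+u_z)\le1+\partial_{e_z}b_z\le1+u_z .
\end{equation}
The function $b_z$ is supported in $Q_z\cap(F^i)_{2\ell_i}$. From $|D^ju_z|\le C\lambda(\lambda/\rho_i)^j$ we get
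\begin{equation}
\label{eq_db}
|Db_z|\le C\lambda^3,\qquad |D^2b_z|\le C\lambda^4/\rho_i .
\end{equation}
Put
\[
T_i=\id+\sum_{z\in Z_i}b_ze_z .
\]
On $Q_z$, we have $DT_i=I+e_z\otimes\nabla b_z$, so $J_{T_i}=1+\partial_{e_z}b_z\ge\frac12$. Off these cubes, $DT_i=I$. Thus $T_i$ is a local diffeomorphism with $|T_i-\id|\le\ell_i$. It is proper, and hence it is a diffeomorphism. We define
\[
g=T_1\circ\dots\circ T_N\circ S .
\]

\underline{Step 3}: \emph{Verification.} Each $S_i$ and $T_i$ moves points by at most $\lambda^{-2}$ and is the identity off $E_{C\lambda^{-2}}$. This gives (a). Part (b) follows from the chain rule, the bounds in Step 1, \eqref{eq_detT} and \eqref{eq_db}, provided that $m$ and $C_1$ are large in terms of $n$. We also require $m\ge3N+2$.

Fix $x$, and put
\[
x_i=S_i\circ\dots\circ S_1(x),\qquad y_i=T_{i+1}\circ\dots\circ T_N\circ S(x),
\]
where $y_N=S(x)$. Only maps with index greater than $i$ are applied in passing from $x_i$ to $y_i$. Thus
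\begin{equation}
\label{eq_close}
|y_i-x_i|\le C\rho_i\lambda^{-2},\qquad |y_i-x|\le C\lambda^{-2}.
\end{equation}
Writing $P_i=DT_i(y_i)$, we have $Dg(x)=P_1\cdots P_N\,DS(x)$.

Suppose that $d_E(x)<\lambda^{-m}$. Then $d_{F^i}(x_i)\le2^N\lambda^{-m}\le C\rho_i\lambda^{-2}$, so $\chi_i(y_i)=1$ by \eqref{eq_close}. By \eqref{eq_detT}, $\det P_i$ is within a factor $2$ of $\prod_{z\in Z_i}\Gamma_z^{\psi_z(y_i)}$. Also,
\[
|\psi_z(y_i)-\psi_z(x)|\log\Gamma_z\le C\lambda^{-2}\log\lambda\le1,
\]
and at most $C$ indices $z$ contribute. Since $C^{-1}\le J_S\le C$, it follows that $J_g(x)$ is within a factor $C$ of $\prod_z\Gamma_z^{\psi_z(x)}$. This is a geometric mean of numbers $\Gamma_z$ with $z\in Z(x)$, so (c) holds.

For (d), let $x$ be arbitrary, and use the identity
\[
AP_1\cdots P_N=A+\sum_{i=1}^NA(P_i-I)P_{i+1}\cdots P_N .
\]
By \eqref{eq_close}, either $P_i=I$, or $A(P_i-I)=(Ae_z)\otimes\nabla b_z(y_i)$ for some $z\in Z(x)$. By \eqref{eq_db}, the sum has norm at most $C\lambda^{3N}\max_{z\in Z(x)}|Ae_z|$. Multiplying on the right by $DS(x)$, which has norm at most $2^N$, gives (d).
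\end{proof}

\section{Small negative powers are Jacobian weights}
\label{sec_small}

Let $C_1$ and $m$ be as in Proposition \ref{prop_step}, and set $\kappa=(n+3)m$. This number depends only on $n$.

\begin{theorem}
\label{thm_small}
Let $0<\sigma\le1$, and suppose that $\emptyset\ne E\subset\R^n$ satisfies $\dim_A E<n-\sigma$. Then $d_E^{\,-\alpha}$ is a Jacobian weight for every $0<\alpha<\sigma/(2\kappa)$.
\end{theorem}

\begin{proof}
Choose $M$ so that $E$ is $(\sigma,M)$-thin. Let $\lambda$ be a large integer, depending on $n,\sigma,M$ and $\alpha$, and put
\[
C_0=2C_1,\qquad L=\lambda^m,\qquad \rho=\lambda^{-mn},\qquad q=\lambda^{-\kappa},\qquad \Lambda=q^{-\alpha}.
\]
Since $0<\kappa\alpha<\sigma/2$, we may assume that
\begin{equation}
\label{eq_Lambda}
\Lambda^{1/n}\ge C_1+C_0+1,\qquad C_0\Lambda\le\tfrac12\lambda^{\sigma/2}.
\end{equation}

Fix $r_0>0$, and let $r_k=q^kr_0$ and $t_k=r_k^{-\alpha/n}$. Starting from $f_0(x)=t_0x$, we construct diffeomorphisms $f_k$ which satisfy
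\begin{equation}
\label{eq_induct}
C_0^{-1}t_k^n\le J_{f_k}\le C_0t_k^n,\qquad |Df_k|\le Lt_k,\qquad |D^2f_k|\le t_k/r_k
\qquad\text{on }E_{r_k}.
\end{equation}

\underline{Step 1}: \emph{The induction.} Suppose that $f_k$ is given. Replacing $E$ by $E/r_k$ and $f_k$ by $f_k(r_k\,\cdot)/(t_kr_k)$, we may assume that $r_k=t_k=1$. The next values are then $r_{k+1}=q$ and $t_{k+1}=\Lambda^{1/n}$. Write $A=Df_k$.

If $z\in\Z^n$ and $\rho z\in E_1$, let $e_z$ be a unit vector minimizing $|A(\rho z)e_z|$, and put $\Gamma_z=\Lambda/\det A(\rho z)$. Then
\begin{equation}
\label{eq_smalldir}
|A(\rho z)e_z|\le(\det A(\rho z))^{1/n}\le C_0,
\end{equation}
and $1\le\Gamma_z\le\frac12\lambda^{\sigma/2}$ by \eqref{eq_Lambda}. For the other $z$, take $\Gamma_z=1$ and any $e_z$. Apply Proposition \ref{prop_step} to $E/\rho$ with these data, and conjugate the resulting map by the dilation $x\mapsto\rho x$. Call the result $g$, and define
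\[
f_{k+1}=f_k\circ g .
\]
Note that $|g-\id|\le\rho$, that $g=\id$ off $E_\rho$, and that $|D^2g|\le\lambda^m/\rho$.

Let $x\in E_q$, and let $B$ be the closed ball with centre $x$ and radius $2\sqrt n\rho$. This ball lies in $E_1$, and it contains $g(x)$ and all the points $\rho z$ with $z\in Z(x/\rho)$. For $y,y'\in B$, \eqref{eq_induct} gives
\[
|A(y)-A(y')|\le4\sqrt n\rho,\qquad
|A(y')^{-1}|\le\frac{|A(y')|^{n-1}}{\det A(y')}\le C_0L^{n-1}.
\]
Thus $|A(y')^{-1}A(y)-I|\le C\lambda^{-m}$. For large $\lambda$, and all $z\in Z(x/\rho)$, we conclude from this and \eqref{eq_smalldir} that
\begin{equation}
\label{eq_frozen}
\tfrac12\Lambda\le\Gamma_z\det A(g(x))\le2\Lambda,\qquad |A(g(x))e_z|\le C_0+1 .
\end{equation}

Since $q\le\rho\lambda^{-m}$, Proposition \ref{prop_step}(c) applies at $x$. Together with \eqref{eq_frozen}, it gives
\[
C_0^{-1}\Lambda\le J_{f_{k+1}}(x)\le C_0\Lambda .
\]
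By Proposition \ref{prop_step}(d), \eqref{eq_frozen} and \eqref{eq_Lambda},
\[
|Df_{k+1}(x)|=|A(g(x))Dg(x)|\le C_1L+\lambda^m(C_0+1)\le L\Lambda^{1/n}.
\]
Finally,
\[
|D^2f_{k+1}(x)|\le|D^2f_k(g(x))|\,|Dg(x)|^2+|A(g(x))|\,|D^2g(x)|
\le\lambda^{2m}+\lambda^{(n+2)m}\le\Lambda^{1/n}/q .
\]
These are the three bounds in \eqref{eq_induct} for $k+1$.

The map $g$ sends $E_1$ into itself, so Proposition \ref{prop_step}(b) also gives cruder bounds on all of $E_1$. In the original scale, they read
\begin{equation}
\label{eq_crude}
|Df_{k+1}|\le\lambda^{2m}t_k,\qquad J_{f_{k+1}}\ge(C_0C_1)^{-1}t_k^n\qquad\text{on }E_{r_k}.
\end{equation}
Moreover, $f_{k+1}=f_k$ off $E_{\rho r_k}$.

\underline{Step 2}: \emph{Global bounds.} Fix $j\ge1$. If $r_{k+1}\le d_E(x)<r_k$ with $0\le k<j$, then $f_j=f_{k+1}$ near $x$, and \eqref{eq_crude} applies. If $d_E(x)\ge r_0$, then $f_j=f_0$ near $x$. If $d_E(x)<r_j$, then \eqref{eq_induct} applies. In all cases,
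\[
|Df_j|^n\lesssim\min\bigl(\max(d_E,r_j),r_0\bigr)^{-\alpha}\lesssim J_{f_j}\le|Df_j|^n,
\]
with constants independent of $j$ and $r_0$.

Take $r_0=q^{-i}$ and $j=2i$, and let $i\to\infty$. The resulting maps are uniformly quasiconformal, and their Jacobians are uniformly comparable to
\[
w_i=\min\bigl(\max(d_E,q^i),q^{-i}\bigr)^{-\alpha}\le1+d_E^{\,-\alpha}.
\]
By \eqref{eq_Aikawa} and dominated convergence, $w_i\to d_E^{\,-\alpha}$ in $L^1_{\rm loc}$. Lemma \ref{lem_limit} completes the proof.
\end{proof}

\section{The full range of exponents}
\label{sec_range}

In Theorem \ref{thm_small}, the constant $M$ affects the distortion of the map but not the range of $\alpha$. To exploit this, we need to know what the map does to $E$.

\begin{lemma}
\label{lem_image}
Let $0<\alpha<n-\dim_A E$ and $\theta=1-\alpha/n$. Suppose that $f$ is quasiconformal and $J_f\approx d_E^{\,-\alpha}$. Then:
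\begin{enumerate}[label=\upshape(\alph*)]
\item $|f(x)-f(y)|\approx|x-y|^\theta$ for all $x\in E$ and $y\in\R^n$.
\item $d_{f(E)}\circ f\approx d_E^{\,\theta}$.
\item $\dim_Af(E)=\theta^{-1}\dim_A E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Proposition \ref{prop_qc}(b) and \eqref{eq_Aikawa}. Taking the infimum over $x\in E$ gives (b). By (a), $f(E)$ is bi-Lipschitz equivalent to $E^\theta$, which gives (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By Proposition \ref{prop_qc}(a), (a) implies (c). By Theorem \ref{thm_DILTV}, (b), (c) and (d) are equivalent. It remains to prove that (d) implies (a).

Let $s=\dim_A E$ and $\theta=1-\alpha/n$, so that (d) reads $s/\theta<n$. Choose $0<\sigma\le1$ with $s/\theta<n-\sigma$. Then choose an integer $k$ so large that $\vartheta=\theta^{1/k}$ satisfies
\[
n(1-\vartheta)<\sigma/(2\kappa).
\]
We claim that, for $j=1,\dots,k$, there is a quasiconformal map $h_j$ with
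\[
J_{h_j}\approx d_E^{\,-n(1-\vartheta^j)}.
\]
The case $j=k$ is (a), and the case $j=1$ follows from Theorem \ref{thm_small}.

Suppose that $h_j$ is given and $j<k$. Since $n(1-\vartheta^j)\le\alpha$, Lemma \ref{lem_image} applies. The set $F=h_j(E)$ therefore satisfies
\[
\dim_AF=s\vartheta^{-j}\le s/\theta<n-\sigma,\qquad d_F\circ h_j\approx d_E^{\,\vartheta^j}.
\]
By Theorem \ref{thm_small}, there is a quasiconformal map $f$ with $J_f\approx d_F^{\,-n(1-\vartheta)}$. For $h_{j+1}=f\circ h_j$, the chain rule gives
\[
J_{h_{j+1}}\approx d_E^{\,-n(1-\vartheta)\vartheta^j}\,d_E^{\,-n(1-\vartheta^j)}=d_E^{\,-n(1-\vartheta^{j+1})}
\quad\text{a.e.}
\]
This proves the claim.
\end{proof}

\section{Consequences and examples}
\label{sec_conseq}

We begin with snowflakes. The necessary condition is elementary.

\begin{lemma}
\label{lem_snow}
Let $X$ be a nonempty metric space, $0<\theta<1$ and $N\ge1$. If $X^\theta$ embeds bi-Lipschitzly into $\R^N$, then $\dim_AX<\theta N$.
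\end{lemma}

\begin{proof}
Let $F$ be the image. Suppose that $d_F<R/k$ on a segment of length $R$, where $k\ge4$ is an integer. Then there are $y_0,\dots,y_k\in F$ with $|y_0-y_k|\ge R/2$ and $|y_i-y_{i-1}|\le3R/k$. The triangle inequality in $X$ gives $R^{1/\theta}\lesssim k(R/k)^{1/\theta}$, which bounds $k$. Hence $F$ is porous on lines, and in particular porous. Thus $\theta^{-1}\dim_AX=\dim_AF<N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_snow}]
Clearly (b) implies (a), and (a) implies (c) by Lemma \ref{lem_snow}. If (c) holds, then $E$ is porous and $\alpha=n(1-\theta)$ satisfies $\alpha<n-\dim_A E$. Theorem \ref{thm_main} and Lemma \ref{lem_image}(a) give (b).
\end{proof}

\begin{corollary}
\label{cor_Assouad}
Let $N\ge1$ be an integer.
\begin{enumerate}[label=\upshape(\alph*)]
\item For $k\ge1$ and $0<\theta<1$, the space $(\R^k)^\theta$ embeds bi-Lipschitzly into $\R^N$ if and only if $N>k/\theta$.
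\item Let $X$ be a metric space with $0<s=\dim_AX<\infty$. There is $\theta_0>0$, depending only on $X$, such that, for $0<\theta<\theta_0$, the space $X^\theta$ embeds bi-Lipschitzly into $\R^N$ if and only if $N>s/\theta$.
\end{enumerate}
\end{corollary}

\begin{proof}
Necessity follows from Lemma \ref{lem_snow}. For sufficiency in (a), apply Theorem \ref{thm_snow} to $\R^k\subset\R^N$. For (b), Assouad's theorem \cite{As} provides a bi-Lipschitz copy $E$ of $X^{1/2}$ in some $\R^{N_0}$. Let $\theta_0=\min(\frac12,s/N_0)$. If $\theta<\theta_0$ and $N>s/\theta$, then $N>N_0$ and $\dim_AE=2s<2\theta N$. Apply Theorem \ref{thm_snow} to $E\subset\R^N$ with the exponent $2\theta$.
\end{proof}

\begin{example}
In every dimension, $|x_1|^{-\alpha}$ is a Jacobian weight for all $0<\alpha<1$. If $E\subset\R^2$ is the standard Sierpi\'nski carpet, then $E^\theta$ embeds bi-Lipschitzly into the plane if and only if $\theta>\log8/\log9$. More generally, every porous set has a quasiconformal image which is bi-Lipschitz equivalent to a snowflake, and hence contains no nonconstant rectifiable curve.
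\end{example}

Next we return to Hardy--Sobolev inequalities. Let $1<p<n$, $p^*=np/(n-p)$ and $\beta<0$. The critical inequality
\begin{equation}
\label{eq_HS}
\Bigl(\int|u|^{p^*}d_E^{\,\beta p^*/p}\Bigr)^{1/p^*}\lesssim\Bigl(\int|\nabla u|^pd_E^{\,\beta}\Bigr)^{1/p}
\end{equation}
is known to hold when $\dim_A E<n+\beta p^*/p$ \cite{LV,DILTV}. Throughout this range, it is the ordinary Sobolev inequality written in other coordinates.

\begin{corollary}
If $\dim_A E<n+\beta p^*/p$, then there is a quasiconformal map $f$ such that, for all $v\in C_c^\infty(\R^n)$, the function $u=v\circ f$ satisfies
\[
\int|u|^{p^*}d_E^{\,\beta p^*/p}\approx\int|v|^{p^*},\qquad
\int|\nabla u|^pd_E^{\,\beta}\approx\int|\nabla v|^p .
\]
\end{corollary}

\begin{proof}
Theorem \ref{thm_main} gives $f$ with $J_f\approx d_E^{\,\beta p^*/p}$. Then $d_E^{\,\beta}\approx J_f^{1-p/n}$ and $|\nabla u|\approx(|\nabla v|\circ f)J_f^{1/n}$ a.e. Now change variables.
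\end{proof}

Finally, we transfer Bishop's example to a distance weight.

\begin{proof}[Proof of Theorem \ref{thm_weak}]
Let $w$ be the weight in Theorem \ref{thm_Bishop}, and choose $p>1$ with $w^p\in A_1$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator, and put
\[
u_j=\bigl(\mathcal M(w^p\chi_{B(0,j)})\bigr)^{1/p},\qquad c_j=\Bigl(\essinf_{B(0,j)}w\Bigr)^{-1}.
\]
The $u_j$ have uniformly bounded $A_1$ constants by the Coifman--Rochberg theorem \cite{CR}. Each $u_j$ tends to $0$ at infinity, and $u_j\approx w$ a.e.\ on $B(0,j)$, uniformly in $j$. Define
\[
v(x)=1+\sum_{j\ge1}c_j\,u_j\Bigl(\frac{x-a_j}{j}\Bigr).
\]
Here the points $a_j$ are chosen inductively, so far apart that the $i$th term is at most $2^{-i}$ on $B_j=B(a_j,j^2)$ whenever $i\ne j$. Then $\mathcal Mv\lesssim v$, and
\begin{equation}
\label{eq_copies}
v(x)\approx c_j\,w\Bigl(\frac{x-a_j}{j}\Bigr)\qquad\text{for a.e. }x\in B_j .
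\end{equation}
In particular, $v$ is an $A_1$ weight.

For each unit lattice square $Q$, let $m_Q=\lceil\int_Qv\rceil$, and divide $Q$ into $m_Q^2$ congruent squares. Let $E$ be the set of the centres of all these small squares. Since $v\ge1$ is doubling, $m_Q\approx\int_Qv$, and neighbouring squares have comparable $m_Q$. On a small square $P\subset Q$ with centre $x_P$, we therefore have $d_E(x)\approx|x-x_P|$. Both the average and the infimum of $d_E^{\,-1}$ over $P$ are then comparable to $m_Q$. It follows that
\begin{equation}
\label{eq_homog}
\int_Bd_E^{\,-1}\approx\int_Bv\qquad\text{for every ball $B$ of radius at least $4$.}
\end{equation}

We check the $A_1$ condition for $d_E^{\,-1}$ on a ball $B$ of radius $r$ with centre in $Q$. If $r\ge4$, it follows from \eqref{eq_homog}, the $A_1$ condition for $v$, and the bound $d_E^{\,-1}\gtrsim m_{Q'}\ge\essinf_{Q'}v$ on each unit square $Q'$. If $1/m_Q\le r<4$, then the average and the infimum of $d_E^{\,-1}$ over $B$ are both comparable to $m_Q$. If $r<1/m_Q$, then $B$ meets boundedly many small squares $P$, and on $B$ the weight is comparable to the sum of the corresponding $A_1$ weights $|x-x_P|^{-1}$. Thus $d_E^{\,-1}\in A_1$, and $E$ is weakly porous by \cite{ALMV}.

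Suppose that $J_f\approx d_E^{\,-1}$ for some quasiconformal $f$, and let
\[
f_j(x)=c_j^{-1/2}j^{-1}f(a_j+jx).
\]
By \eqref{eq_homog} and \eqref{eq_copies}, for each ball $B$ and all large $j$, we have $\int_BJ_{f_j}\approx\int_Bw$, with constants independent of $B$ and $j$. By Lemma \ref{lem_limit}, $w$ is a Jacobian weight, which is a contradiction.
\end{proof}

\section{Further results}
\label{sec_extra}

This section treats positive powers. Near a set which is porous on lines, the derivative of a small perturbation can be prescribed almost freely. The next lemma is a uniform version of a known construction of locally flat functions on purely unrectifiable sets; compare \cite{Ba,AGPP}.

\begin{lemma}
\label{lem_flat}
Let $F\ne\emptyset$ be porous on lines with constant $c$, and let $0<\epsilon<1$. There are $0<\delta\le\frac14$ and $M\ge1$, depending only on $n,c,\epsilon$, and a smooth map $\Psi:\R^n\to\R^n$ vanishing off $F_{1/2}$, such that
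\[
|\Psi|\le\epsilon,\qquad |D\Psi|,|D^2\Psi|\le M,\qquad |D\Psi-I|\le\epsilon\ \text{ on }F_\delta .
\]
\end{lemma}

\begin{proof}
Let $\epsilon'=\epsilon/\sqrt n$. We claim that there is $\delta'=\delta'(n,c,\epsilon)\in(0,1)$ such that every curve of length at most $1/\epsilon'$, whose endpoints are at distance at least $1$, has length at least $\delta'$ outside $F_{\delta'}$.

Otherwise, there are sets $F^j$, porous on lines with constant $c$, and $1$-Lipschitz curves $\gamma_j:[0,1/\epsilon']\to\R^n$ with $\gamma_j(0)=0$ and $|\gamma_j(1/\epsilon')|\ge1$, such that $d_{F^j}\le2/j$ on $\gamma_j$. Along a subsequence, $\gamma_j$ converges to a nonconstant Lipschitz curve $\gamma$, and $d_{F^j}$ converges locally uniformly to a $1$-Lipschitz function $\Delta$. We have $\Delta=0$ on $\gamma$, and $\max_I\Delta\ge c|I|$ for every segment $I$. Choose $\tau$ with $\gamma'(\tau)\ne0$. Then $\Delta=o(h)$ on the segment $\gamma(\tau)+[0,h]\gamma'(\tau)$ as $h\downarrow0$. This contradiction proves the claim.

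Let $\omega=\epsilon'$ on $F_{\delta'}$ and $\omega=1/\delta'$ elsewhere. By the claim, $\int_\gamma\omega\,ds\ge1$ for every rectifiable curve whose endpoints are at distance at least $1$. Subdividing, we get $\int_\gamma\omega\,ds\ge|x-y|-1$ for every rectifiable curve from $y$ to $x$. For $i=1,\dots,n$, define
\[
u_i(x)=\inf\Bigl(y_i+\int_\gamma\omega\,ds\Bigr),
\]
where the infimum is over all $y\in\R^n$ and all rectifiable curves $\gamma$ from $y$ to $x$. Then $x_i-1\le u_i(x)\le x_i$. The function $u_i$ is $(1/\delta')$-Lipschitz, and $|\nabla u_i|\le\epsilon'$ a.e.\ in the open set $F_{\delta'}$.

Mollifying $\id-(u_1,\dots,u_n)$ at scale $\delta'/2$, we obtain a smooth map $\Psi_1$ with $|\Psi_1|\le\sqrt n$ and $|D\Psi_1-I|\le\epsilon$ on $F_{\delta'/2}$. Its first two derivatives are bounded in terms of $n$ and $\delta'$. Now carry out this construction for the set $F/\epsilon'$, and let $\Psi(x)=\chi(x)\epsilon'\Psi_1(x/\epsilon')$, where $\chi$ is the cutoff \eqref{eq_cutoff} for $F$ and $r=\frac12$. The lemma holds with $\delta=\epsilon'\delta'/4$.
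\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_pos}]
Clearly (b) implies (a). Suppose that (a) holds, with $J_f\approx d_E^{\,\alpha}$. Then $|Df|\lesssim d_E^{\,\alpha/n}$ a.e., so $f$ is locally Lipschitz. For a segment $I=[x,y]$, porosity, Proposition \ref{prop_qc}(b) and the continuity of $d_E$ give
\[
|I|^{n+\alpha}\lesssim\int_{B(x,|I|)}d_E^{\,\alpha}\approx|f(x)-f(y)|^n\lesssim|I|^n\max_Id_E^{\,\alpha}.
\]
Thus (c) holds.

Now assume (c). Let $\delta$ and $M$ be given by Lemma \ref{lem_flat} with $\epsilon=\frac1{12}$, and put $\eta=1/(8M)$. Let $0<q\le\delta$ be small in terms of $n$ and $M$, and let $\alpha>0$ be so small that $t=q^{\alpha/n}\ge1-\eta$. Fix $r_0>0$, and put $r_k=q^kr_0$ and $t_k=r_k^{\alpha/n}$. Starting from $f_0(x)=t_0x$, we construct smooth maps $f_k$ such that
\begin{equation}
\label{eq_induct2}
|Df_k-t_kI|\le\eta t_k,\qquad |D^2f_k|\le\eta t_k/r_k\qquad\text{on }E_{r_k}.
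\end{equation}

As before, we rescale so that $r_k=t_k=1$. Let $\Psi$ be given by Lemma \ref{lem_flat} for the rescaled set $E$, and let $G$ be the mollification of $tI-Df_k$ at scale $\frac14$. On $E_{1/2}$,
\[
|G-(tI-Df_k)|\le\eta/4,\qquad |G|\le2\eta,\qquad |DG|\le\eta,\qquad |D^2G|\le C\eta .
\]
Define $f_{k+1}=f_k+G\Psi$. Then
\[
Df_{k+1}-tI=(Df_k-tI+G)+G(D\Psi-I)+(DG)\Psi .
\]
On $E_q$, the right-hand side has norm at most $\eta/4+3\eta\epsilon=\eta/2\le\eta t$. Also, $|D^2f_{k+1}|\le CM\eta\le\eta t/q$ there, if $q$ is small enough. This proves \eqref{eq_induct2} for $k+1$. Furthermore, $f_{k+1}=f_k$ off $E_{1/2}$, and $|Df_{k+1}-I|\le4M\eta=\frac12$ on $E_1$.

Return to the original scale. As in Step 2 of the proof of Theorem \ref{thm_small}, for each $j$ and $x$ there is $k\in\{0,\dots,j\}$ such that
\[
|Df_j(x)-t_kI|\le t_k/2,\qquad t_k^n\approx\min\bigl(\max(d_E(x),r_j),r_0\bigr)^\alpha .
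\]
In particular, $\langle f_j(x)-f_j(y),x-y\rangle\ge\frac12t_j|x-y|^2$, so $f_j$ is a diffeomorphism. The maps $f_j$ are uniformly quasiconformal, with Jacobians uniformly comparable to the truncations of $d_E^{\,\alpha}$ above. Taking $r_0=q^{-i}$ and $j=2i$, and applying Lemma \ref{lem_limit}, we obtain (b).
\end{proof}

\end{document}
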